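\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{The Free Energy of Spherical Spin Glasses\\ with Vector Spins of Extensive Rank}
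\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Crisanti--Sommers formula for $n$ constrained copies of a spherical mixed $p$-spin model in dimension $N$, where $n$ may be proportional to $N$. No convexity or parity is assumed, and the error is $O(N^{-1/10})$ uniformly in $n$. The entropy in the formula is the Legendre transform of a hierarchical matrix integral. For $\alpha N$ orthonormal copies with interactions of degree at least three, we compute the limits of the free energy and of the ground state energy. They are given by Parisi formulas in which free entropies replace the log determinants of the finite rank theory. The main obstacle is that the overlap matrix does not concentrate in the Hilbert--Schmidt norm at extensive rank.
\end{abstract}

\section{Introduction}

Crisanti and Sommers \cite{CS} predicted a variational formula for the free energy of spherical spin glasses. It was established by Talagrand \cite{Tal} for even mixtures and by W.-K.~Chen \cite{WKC} in general. Panchenko and Talagrand \cite{PT} considered $n$ copies of the model whose mutual overlaps are constrained to a matrix $Q$, and proved an upper bound on the free energy. Ko proved the matching lower bound \cite{Ko1} and gave the answer its Crisanti--Sommers form \cite{Ko2}, an infimum over monotone paths of $n\times n$ matrices. The zero temperature limit was studied in \cite{AZ}, and H.-B.~Chen \cite{HBC} recently removed the convexity assumption. In all of these results $n$ is fixed as the dimension $N$ grows.

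In this paper $n$ may be as large as a constant multiple of $N$. We prove a Crisanti--Sommers formula that holds uniformly over this range, and we evaluate the limit when the copies are orthonormal. In particular, we determine the maximum of the diagonal sum of a Gaussian tensor over all orthonormal bases.

Two features of the finite rank theory are lost in this regime. First, the constraint consists of order $N^2$ equations. The coordinates do not decouple, and a single Lagrange multiplier no longer accounts for the constraint. Second, the overlap matrix of two replicas has about as many entries as the system has degrees of freedom. Fluctuations of size $N^{-1/2}$ in each entry add up to a macroscopic matrix, so the overlap does not concentrate. Our remedy is to split the fluctuation into a part that is small in every entry and a part that is small in mean square. Interactions of degree at least three see neither part. Subsection~\ref{sub:outline} describes the argument.

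Vector spins of growing dimension have been studied in special cases. Husson and Ko \cite{HK} treated the spherical $2$-spin model with $n=o(N)$. At extensive rank, $2$-spin models are related to the spherical integrals of \cite{Mat,GZ}. In matrix inference, sublinear rank was treated in \cite{BKR}, and the extensive rank regime was explored in \cite{BCKO}. We are not aware of an earlier Parisi-type formula for $p$-spin interactions at extensive rank.

\subsection{The Model and the Free Energy}

Let $N\ge2$. The constraint $Q$ is an $n\times n$ positive semidefinite matrix with unit diagonal, rank at most $N$, and $\|Q\|_{\op}\le K$. Taking the trace shows that $n\le KN$. A configuration is a matrix in
\[
\Sigma=\{\sigma\in\R^{N\times n}\mid \sigma^\T\sigma=NQ\},
\]
and its columns $\sigma(1),\dots,\sigma(n)$ lie on the sphere of radius $\sqrt N$. The group $O(N)$ acts transitively on $\Sigma$ by left multiplication. We write $\lambda$ for the invariant probability measure. The Hamiltonian is that of \cite{Ko2},
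\begin{equation}\label{eq:H}
H(\sigma)=\sum_{p\ge2}\sum_{j\le n}\frac{\beta_p(j)}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p\le N}g_{i_1,\dots,i_p}\,\sigma_{i_1}(j)\cdots\sigma_{i_p}(j),
\end{equation}
where the $g_{i_1,\dots,i_p}$ are independent standard Gaussians shared by all copies. The sum over $p$ is finite. Odd $p$ is allowed, the $\beta_p(j)$ may have any signs, and we assume
\[
\sum_{p\ge2}p\max_{j\le n}\beta_p(j)^2\le L .
\]
The letter $C$ denotes constants that depend only on $K$ and $L$, unless stated otherwise. The free energy per spin is
\[
F_N=\frac1{Nn}\E\log\int_\Sigma e^{H(\sigma)}\,d\lambda(\sigma).
\]

Let $H^{(2)}$ be the term $p=2$ of \eqref{eq:H}. In terms of the overlap $R(\sigma,\tau)=\sigma^\T\tau/N$, the covariance of $H-H^{(2)}$ is $Nn\,\Xi(R(\sigma,\tau))$, where
\[
\Xi(R)=\frac1n\sum_{i,j\le n}\sum_{p\ge3}\beta_p(i)\beta_p(j)R_{ij}^p .
\]
For $N\times n$ matrices we write $y\cdot\sigma=\tr(y^\T\sigma)$ and $|y|^2=y\cdot y$. For $n\times n$ matrices we use the normalized inner product $\langle A,B\rangle=\frac1n\tr(A^\T B)$, its norm $\|A\|_2$, and $\|A\|_\infty=\max_{i,j}|A_{ij}|$. Inequalities between symmetric matrices refer to the positive semidefinite order.

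\begin{rem}
As in \cite{HBC}, the constraint is imposed exactly. For fixed $n$, the free energy in \cite{Ko2} also contains the cost $\frac12\log\det Q$ of meeting it. We omit the external field of \cite{Ko2}, because a field with bounded entries changes $F_N$ by $O(n^{-1/2})$.
\end{rem}

\subsection{The Crisanti--Sommers Formula at Extensive Rank}

Let $\cA$ be the set of monotone step paths $B$ on $[0,1)$. Such a path equals $B_k$ on $[x_k,x_{k+1})$, where $r\ge1$ and
\[
0=x_0<x_1<\dots<x_r=1,\qquad 0\le B_0\le\dots\le B_{r-1}.
\]
Let $\cK$ be the set of $P\in\cA$ whose values are at most $Q$. For paths we write
\[
\langle P,B\rangle=\int_0^1\langle P(u),B(u)\rangle\,du,\qquad \Xi(P)=\int_0^1\Xi(P(u))\,du .
\]

Given $B\in\cA$, put $A_0=B_0$ and $A_k=B_k-B_{k-1}$. Let $z_0,\dots,z_{r-1}$ be independent $N\times n$ matrices, where the rows of $z_k$ are independent centered Gaussian vectors with covariance $A_k$. Define
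\begin{equation}\label{eq:rec}
X_{r-1}(y)=\log\int_\Sigma e^{H^{(2)}(\sigma)+y\cdot\sigma}\,d\lambda(\sigma),\qquad
X_{k-1}(y)=\frac1{x_k}\log\E_{z_k}e^{x_kX_k(y+z_k)},
\end{equation}
for $1\le k\le r-1$, and set
\[
\psi_N(B)=\langle Q,B_{r-1}\rangle-\frac2{Nn}\E X_0(z_0).
\]
Refining the partition does not change $\psi_N(B)$. This is the free energy of a matrix model: it involves only Gaussian matrices, and none of the tensors of degree $p\ge3$. The Crisanti--Sommers functional of $P\in\cK$ is
\begin{equation}\label{eq:CS}
\sC_N(P)=\frac12\Big[\Xi(Q)-\Xi(P)+\sS_N(P)\Big],\qquad
\sS_N(P)=\sup_{B\in\cA}\big\{\langle P,B\rangle-\psi_N(B)\big\}.
\end{equation}

\begin{theo}\label{thm:CS}
For all $N$, $n$, $Q$ and $(\beta_p(j))$ as above,
\[
\Big|F_N-\inf_{P\in\cK}\sC_N(P)\Big|\le CN^{-1/10}.
\]
\end{theo}

With $P_r=Q$, summation by parts turns $\Xi(Q)-\Xi(P)$ into $\sum_{k=1}^rx_k(\Xi(P_k)-\Xi(P_{k-1}))$, which is the energy term of the functional in \cite{Ko2}. The entropy $\sS_N$ takes the place of the remaining terms. For fixed $n$ and $H^{(2)}=0$, the limit of $\psi_N$ is an explicit expression in log determinants \cite{HBC}.

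\begin{rem}
The $2$-spin term is kept inside $\psi_N$ for a reason. If $Q=I$ and $\sigma,\tau$ are independent with law $\lambda$, then $R(\sigma,\tau)$ has mean zero while $\E\|R(\sigma,\tau)\|_2^2=n/N$. A quadratic covariance therefore feels the fluctuations of the overlap.
\end{rem}

\subsection{The Limit of the Free Energy for Orthonormal Copies}\label{sub:ortho}

We now take $Q=I$ and $n/N\to\alpha\in(0,1]$, with inverse temperatures $\beta_p(j)=\beta_p$ that depend on neither $j$ nor $N$. We assume that $\beta_2=0$ or $\alpha=1$. Put
\[
\xi(q)=\sum_{p\ge3}\beta_p^2q^p,\qquad\theta(q)=q\xi'(q)-\xi(q),
\]
and assume that $\xi$ is not identically zero.

The limit is expressed through two objects from random matrix theory. Let $\cM_1$ and $\cM_2$ be the probability measures on $[0,\infty)$ with finite first and second moment, equipped with the Wasserstein distances $W_1$ and $W_2$. We write $\|\mu\|^2=\int s^2d\mu$, and $c\mu$ for the image of $\mu$ under $s\mapsto cs$. For $y\in\R^{N\times n}$, let $\mu_y$ be the empirical law of its $n$ singular values.

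The first object is the rectangular free entropy
\[
\chi_\alpha(\mu)=\frac\alpha2\iint\log|s^2-s'^2|\,d\mu(s)\,d\mu(s')+(1-\alpha)\int\log s\,d\mu(s)+c_\alpha .
\]
The constant $c_\alpha$ makes $\chi_\alpha$ vanish at the Marchenko--Pastur singular value law of ratio $\alpha$ with $\|\mu\|=1$. Let $g$ be a standard Gaussian $N\times n$ matrix and $a>0$. By \cite{HP}, the singular value law of $\sqrt{a/N}\,g$ satisfies a large deviation principle in the weak topology, at speed $Nn$, with good rate function
\begin{equation}\label{eq:J}
J_a(\mu)=\frac{\|\mu\|^2}{2a}-\chi_\alpha(\mu)+\frac{\log a-1}2\ \ge0 .
\end{equation}

The second object is the rectangular spherical integral
\[
\sI_N(y,y')=\frac1{Nn}\log\int_{O(N)}\int_{O(n)}e^{N\,y\cdot Uy'V}\,dV\,dU .
\]
Suppose that $y,y'$ have bounded operator norms, and that $\mu_y\to\mu$ and $\mu_{y'}\to\nu$, where $\mu$ and $\nu$ have bounded densities. Guionnet and Huang \cite[Theorem 1.1]{GH} proved that $\sI_N(y,y')$ then converges to a limit $\sI_\alpha(\mu,\nu)$. Diagonalizing $y$ and $\tilde y$ gives
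\begin{equation}\label{eq:Ilip}
|\sI_N(y,y')-\sI_N(\tilde y,y')|\le\min\big\{W_2(\mu_y,\mu_{\tilde y})\|\mu_{y'}\|,\ W_1(\mu_y,\mu_{\tilde y})\|y'\|_{\op}\big\},
\end{equation}
and $\sI_N$ is symmetric. Hence $\sI_\alpha$ extends continuously to $\cM_2\times\cM_2$, and the convergence holds whenever $\mu_y$ and $\mu_{y'}$ converge in $W_2$. The cost of moving from $\nu$ to $\mu$ in time $a$ is
\begin{equation}\label{eq:cost}
\sJ_a(\nu,\mu)=J_a(\mu)+\frac{\|\nu\|^2}{2a}-\sI_\alpha(a^{-1}\mu,\nu).
\end{equation}

Consider sequences
\begin{equation}\label{eq:seq}
0<x_1<\dots<x_r<1,\qquad 0=q_0<q_1<\dots<q_r=1,
\end{equation}
and put $a_k=\xi'(q_k)-\xi'(q_{k-1})$ and $\mu_0=\delta_0$. The Parisi functional is
\begin{align}
\sP_\alpha(x,q)=\sup_{\mu_1,\dots,\mu_r\in\cM_2}\Big\{\sI_\alpha(\mu_r,\delta_1)&-\sum_{k=1}^r\frac1{x_k}\sJ_{a_k}(\mu_{k-1},\mu_k)\Big\}\notag\\
&-\frac12\sum_{k=1}^rx_k\big(\theta(q_k)-\theta(q_{k-1})\big).\label{eq:parisi}
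\end{align}

\begin{theo}\label{thm:limit}
Under the assumptions of this subsection,
\[
\lim_{N\to\infty}F_N=\inf_{r,x,q}\sP_\alpha(x,q),
\]
where the infimum is over $r\ge1$ and sequences \eqref{eq:seq}.
\end{theo}

\begin{rem}
The functional is explicit. For measures of finite entropy, the formula for $\sI_\alpha$ in \cite{GH} becomes, in our normalization,
\[
\sJ_a(\nu,\mu)=\frac12\inf\int_0^a\!\!\int_0^\infty\Big(v^2+\frac{\pi^2\alpha^2}{12}\rho^2+\frac{(1-\alpha)^2}{4s^2}\Big)\rho\,ds\,dt-\frac12\big(\chi_\alpha(\mu)-\chi_\alpha(\nu)\big).
\]
The infimum is over solutions of $\partial_t\rho+\partial_s(\rho v)=0$ going from $\nu$ to $\mu$. Thus \eqref{eq:parisi} contains increments of free entropy weighted by $1/x_k$, where the Parisi functional of \cite{Ko1,Ko2} has increments of log determinants. Our proofs use only the existence of $\sI_\alpha$.
\end{rem}

At zero temperature, define $\sG_\alpha(x,q)$ by \eqref{eq:parisi} with $\sI_\alpha(\mu_r,\delta_1)$ replaced by $\int s\,d\mu_r$, and drop the requirement $x_r<1$ in \eqref{eq:seq}.

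\begin{theo}\label{thm:GS}
Under the same assumptions,
\[
\lim_{N\to\infty}\frac1{Nn}\E\max_{\sigma\in\Sigma}H(\sigma)=\inf_{r,x,q}\sG_\alpha(x,q).
\]
If $\xi(q)=q^p$ with $p\ge3$, then for every $\alpha\in(0,1]$ this limit is strictly smaller than the ground state energy of a single copy.
\end{theo}

By Gaussian concentration, both limits also hold almost surely without the expectation.

\begin{rem}
Theorem~\ref{thm:CS} covers every $Q$ and every mixture, but it compares two quantities at finite $N$. We evaluate the limit only in the setting of this subsection. In general $\psi_N$ is a model of several noncommuting matrices, and we do not compute its limit.
\end{rem}

\subsection{Outline of the Paper}\label{sub:outline}

We follow the interpolation method of Guerra \cite{Gue}, in the Hamilton--Jacobi form of Mourrat \cite{Mou}. We use two ideas from the recent solution of non-convex models of fixed dimension.

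The first is that the disorder is log-concave once the sampled configuration is fixed. This idea is credited in \cite{BCHIM} to Aronow and Lopatto; see \cite{AL}. It is combined with a transitive symmetry in \cite{Ho,BCHIM,BoM} to control overlaps, and related estimates appear in \cite{Int}. The second is that convexity of the initial condition leads to a Hopf formula \cite{CIM,CM,HBC}.

Those works fix the dimension of the spin, and concentration of the overlap in their sense is false when $n$ is proportional to $N$. Our main new step is in Section~\ref{sec:HJ}. We show that one level of a weak hierarchical field determines the spin in any prescribed direction, with sub-Gaussian error. This controls all $n^2$ entries of the overlap at once, up to a remainder that is small in mean square.

In Section~\ref{sec:CS} we prove Theorem~\ref{thm:CS} by an adaptive interpolation, in the spirit of \cite{BM}, and a fixed point argument. In Section~\ref{sec:limit} we reduce the orthonormal case to scalar paths and compute the limit of the recursion \eqref{eq:rec}. Section~\ref{sec:GS} treats the ground state. Appendix~\ref{app} proves that $\psi_N$ is convex, which is needed only for the lower bound in Theorem~\ref{thm:CS}.

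\section{The Derivatives of the Interpolating Free Energy}\label{sec:HJ}

For $t\in[0,1]$, let $H_t=H^{(2)}+\sqrt t\,(H-H^{(2)})$. From now on $X_k$ is defined by \eqref{eq:rec} with $H_t$ in place of $H^{(2)}$. Set
\[
f(t,B)=t\,\Xi(Q)+\langle Q,B_{r-1}\rangle-\frac2{Nn}\E X_0(z_0),
\]
so that
\begin{equation}\label{eq:ends}
f(0,B)=\psi_N(B),\qquad f(1,0)=\Xi(Q)-2F_N .
\end{equation}
Let $r_N=\lceil N^{1/5}\rceil+2$ and $\eps=r_N^{-3/2}$. Denote by $\cA_N\subset\cA$ and $\cK_N\subset\cK$ the paths on the partition $x_k=k/r_N$. Let $B^\star\in\cA_N$ be the path with $B^\star_k=(k+1)\eps I$. The goal of this section is the following lemma.

\begin{lem}\label{lem:HJ}
For each $(t,B)$ there is a path $P^{t,B}\in\cK$, constant on the steps of $B$, such that
\begin{equation}\label{eq:grad}
\frac d{ds}f\big(t,B+s(B'-B)\big)\Big|_{s=0^+}=\langle P^{t,B},B'-B\rangle\qquad\text{for all }B'\in\cA .
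\end{equation}
If $B\in B^\star+\cA_N$, then
\begin{equation}\label{eq:HJ}
\big|\partial_tf(t,B)-\Xi(P^{t,B})\big|\le CN^{-1/10}.
\end{equation}
\end{lem}

\subsection{The Tilted Measure}

Write $z_k=g_kA_k^{1/2}$ with $g_k$ standard Gaussian. We call $g_k$ the variables of level $k$, and we count the disorder of $H$ as part of level $0$. Let $\cF_k$ be generated by the levels $0,\dots,k$, and let $\cF_{-1}$ be trivial. Abbreviate $X_k=X_k(z_0+\dots+z_k)$ and $\Delta_k=x_{k+1}-x_k$.

We define a joint law $\bP$ of the Gaussian variables and a configuration $\sigma$, with expectation $\bE$. Level $0$ keeps its Gaussian law. Given $\cF_{k-1}$, the law of $g_k$ is tilted by $e^{x_k(X_k-X_{k-1})}$. Given $\cF_{r-1}$, the configuration is drawn from the Gibbs measure in \eqref{eq:rec}. The density of $\bP$ with respect to the product of the Gaussian measure and $\lambda$ is then
\begin{equation}\label{eq:density}
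\exp\Big(H_t(\sigma)+\sum_{k<r}z_k\cdot\sigma-\sum_{k<r}\Delta_kX_k\Big).
\end{equation}
We use three properties of $\bP$.

\medskip\noindent(a)~\emph{Invariance.} The law $\bP$ is unchanged if one element of $O(N)$ acts simultaneously on $\sigma$, on the $g_k$, and on every index of the disorder tensors. In particular $\sigma$ has law $\lambda$. By transitivity, the conditional mean given $\sigma$ of any invariant function is constant.

\medskip\noindent(b)~\emph{Log-concavity.} By H\"older's inequality and induction, each $X_k$ is convex in the Gaussian variables. Conditionally on $\sigma$ and $\cF_{l-1}$, the remaining Gaussian variables $g$ therefore have a log-concave density with respect to the standard Gaussian measure. For such a law, the Brascamp--Lieb moment inequality \cite[Theorem 5.1]{BL} bounds the centered moments of a linear form by its Gaussian moments:
\begin{equation}\label{eq:BL}
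\|v\cdot g-\text{(its mean)}\|_{L^m}\le\sqrt m\,|v|\qquad\text{for } m\ge1 .
\end{equation}

\medskip\noindent(c)~\emph{Integration by parts.} Suppose that a standard Gaussian coordinate $\gamma$ of level $l$ enters the Hamiltonian as $\gamma\,h(\sigma)$. By induction, $\partial_\gamma X_k=\bE[h(\sigma)\mid\cF_k]$ for $k\ge l$. Integrating by parts against \eqref{eq:density} gives
\begin{equation}\label{eq:ibp}
\bE[\gamma\mid\sigma,\cF_{l-1}]=h(\sigma)-\sum_{k\ge l}\Delta_k\,\bE\big[\,\bE[h(\sigma)\mid\cF_k]\,\big|\,\sigma,\cF_{l-1}\big].
\end{equation}

\medskip
Let $\tau^k$ be a conditionally independent copy of $\sigma$ given $\cF_k$. Suppose that the Gaussian field of level $l$ has a covariance $\kappa_l(\sigma,\tau)$ that is affine in a parameter $s\in[0,1]$. Realize it as $\sqrt{1-s}$ times one field plus $\sqrt s$ times an independent one. Differentiating the recursion and applying \eqref{eq:ibp} to each coordinate yields
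\begin{equation}\label{eq:der}
\frac d{ds}\E X_0=\frac12\sum_{l<r}\bE\Big[\dot\kappa_l(\sigma,\sigma)-\sum_{k\ge l}\Delta_k\,\dot\kappa_l(\sigma,\tau^k)\Big].
\end{equation}
The right side is continuous up to the endpoints. This identity holds for any reference measure and does not use invariance.

Define
\[
M_k=\bE[\sigma\mid\cF_k],\qquad P_k=\frac1N\bE M_k^\T M_k=\bE R(\sigma,\tau^k).
\]
Since $(M_k)$ is a martingale, $0\le P_0\le\dots\le P_{r-1}\le Q$. These matrices define the path $P^{t,B}$, which is unchanged when the partition is refined. Applying \eqref{eq:der} on a common partition of $B$ and $B'$ gives \eqref{eq:grad}. It also gives
\begin{equation}\label{eq:dt}
\partial_tf(t,B)=\sum_{k<r}\Delta_k\,\bE\,\Xi\big(R(\sigma,\tau^k)\big).
\end{equation}

\subsection{Concentration of the Magnetizations}

In the rest of this section $B\in B^\star+\cA_N$. Thus $r=r_N$, $\Delta_k=1/r$ and $A_k\ge\eps I$. Put $w_k=g_kA_k^{-1/2}$. In matrix form, \eqref{eq:ibp} reads
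\begin{equation}\label{eq:w}
\bE[w_k\mid\sigma,\cF_{k-1}]=\sigma-\frac1r\sum_{l\ge k}\bE[M_l\mid\sigma,\cF_{k-1}].
\end{equation}
The next lemma says that $M_k$ determines $\sigma$ in every direction chosen before level $k$.

\begin{lem}\label{lem:pin}
Let $1\le k\le r-1$, $m\ge1$ and $v\in\R^{N\times n}$. For every realization of $\cF_{k-1}$,
\[
\bE\big[\,|v\cdot(\sigma-M_k)|^m\,\big|\,\cF_{k-1}\big]^{1/m}\le\frac4{x_k^2}\sqrt{\frac m\eps}\,|v| .
\]
\end{lem}

\begin{proof}
All expectations and norms in this proof are conditional on $\cF_{k-1}$. Put
\[
\phi=v\cdot\sigma,\qquad\zeta=v\cdot w_k,\qquad\bar\zeta=\bE[\zeta\mid\sigma],\qquad\eta=\sqrt{m/\eps}\,|v| .
\]
Since $\zeta=(vA_k^{-1/2})\cdot g_k$, the bound \eqref{eq:BL} gives $\|\zeta-\bar\zeta\|_{L^m}\le\eta$. Consider the operator on functions of $\sigma$ defined by
\[
Th=\frac1r\sum_{l\ge k}\bE\big[\,\bE[h\mid\cF_l]\,\big|\,\sigma\big].
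\]
Its norm on $L^m$ is at most $1-x_k$, so $(1-T)^{-1}$ has norm at most $1/x_k$. Equation \eqref{eq:w} says that $\bar\zeta=(1-T)\phi$. Because $\zeta$ is $\cF_l$-measurable for $l\ge k$,
\[
(1-T)(x_k\phi-\bar\zeta)=T\bar\zeta-(1-x_k)\bar\zeta=\frac1r\sum_{l\ge k}\bE\big[\,\bE[\bar\zeta-\zeta\mid\cF_l]\,\big|\,\sigma\big].
\]
The right side has norm at most $\eta$. Hence $\|x_k\phi-\bar\zeta\|_{L^m}\le\eta/x_k$, and
\[
\|\phi-\zeta/x_k\|_{L^m}\le2\eta/x_k^2 .
\]
As $\zeta$ is $\cF_k$-measurable, the same bound holds for $\bE[\phi\mid\cF_k]-\zeta/x_k$. The triangle inequality finishes the proof.
\end{proof}

The matrix $M_k^\T M_k$ need not concentrate, but its conditional mean one level earlier does.

\begin{lem}\label{lem:Gamma}
For $1\le k\le r-2$, let $\Gamma_k=\frac1N\bE[M_k^\T M_k\mid\cF_{k-1}]$. For all $i,j\le n$ and $m\ge1$,
\[
\|(\Gamma_k-P_k)_{ij}\|_{L^m(\bP)}\le2r\sqrt{\frac m{\eps N}} .
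\]
\end{lem}

\begin{proof}
Let $Y_k=\sigma^\T w_k/N$. Given $\sigma$, each entry of $Y_k$ is a linear form in $g_k$ of norm at most $(\eps N)^{-1/2}$. By (a), $\bE[Y_k\mid\sigma]$ is constant. So \eqref{eq:BL} gives
\[
\|(Y_k-\bE Y_k)_{ij}\|_{L^m}\le\sqrt{m/(\eps N)} .
\]
Multiplying \eqref{eq:w} by $\sigma^\T/N$ and averaging over $\sigma$ gives
\[
\bE[Y_k\mid\cF_{k-1}]=Q-\frac1{rN}\sum_{l\ge k}\bE[M_l^\T M_l\mid\cF_{k-1}].
\]
The same identity at level $k+1$, conditioned further on $\cF_{k-1}$, shows that
\[
\Gamma_k=r\,\bE[Y_{k+1}-Y_k\mid\cF_{k-1}].
\]
Since $\bE\Gamma_k=P_k$, the lemma follows from Jensen's inequality.
\end{proof}

\subsection{Splitting the Overlap}

Let $d_k=\frac1n\tr(P_k-P_{k-1})=\frac1{Nn}\bE|M_k-M_{k-1}|^2$. These numbers are nonnegative and their sum is at most $1$.

\begin{lem}\label{lem:split}
For $1\le k\le r-2$, there are random matrices $E$ and $D$ with $R(\sigma,\tau^{k-1})-P_{k-1}=E+D$ and
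\[
\bE\|E\|_\infty\le C(x_k^{-2}+r)\sqrt{\frac{\log N}{\eps N}},\qquad\bE\|D\|_2\le4\sqrt{Kd_k}.
\]
\end{lem}

\begin{proof}
Realize $\tau=\tau^{k-1}$ by resampling all levels from $k$ on. Let $M_k'$ be the analogue of $M_k$ on the resampled branch. Set
\begin{align*}
E&=\frac1N(\sigma-M_k)^\T\tau+\frac1NM_k^\T(\tau-M_k')+(\Gamma_k-P_k),\\
D&=\frac1N\big(M_k^\T M_k'-M_{k-1}^\T M_{k-1}\big)-\Big(\Gamma_k-\frac1NM_{k-1}^\T M_{k-1}\Big)+(P_k-P_{k-1}).
\end{align*}
Their sum is $R(\sigma,\tau)-P_{k-1}$.

The two branches are independent given $\cF_{k-1}$, and the columns of $\tau$ and $M_k$ have length at most $\sqrt N$. We may therefore fix one branch and apply Lemma~\ref{lem:pin} to the other. Together with Lemma~\ref{lem:Gamma}, this gives
\[
\|E_{ij}\|_{L^m}\le(8x_k^{-2}+2r)\sqrt{m/(\eps N)} .
\]
Now use $\bE\|E\|_\infty\le n^{2/m}\max_{i,j}\|E_{ij}\|_{L^m}$ with $m=2+2\log n$.

Every magnetization is an average of configurations, so its operator norm is at most $\sqrt{KN}$. The first term of $D$ thus has norm at most
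\[
\sqrt{K/(Nn)}\,\big(|M_k-M_{k-1}|+|M_k'-M_{k-1}|\big),
\]
whose mean is at most $2\sqrt{Kd_k}$. Each of the other two brackets in $D$ is a matrix $G$ with $0\le G\le KI$ and $\frac1n\bE\tr G=d_k$. For such a matrix $\bE\|G\|_2^2\le Kd_k$.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Lemma~\ref{lem:HJ}]
It remains to prove \eqref{eq:HJ}. Let $R,R'$ have entries in $[-1,1]$ and operator norm at most $K$. All overlaps and all values of paths in $\cK$ are of this form. For $p\ge3$ and $a,b\in[-1,1]$ we have $|a^p-b^p|\le p|a-b|(a^2+b^2)$. So if $R-R'=E+D$, then
\begin{align}
|\Xi(R)-\Xi(R')|&\le\frac Ln\sum_{i,j}\big(|E_{ij}|+|D_{ij}|\big)\big(R_{ij}^2+R_{ij}'^2\big)\notag\\
&\le2LK^2\|E\|_\infty+2LK\|D\|_2 .\label{eq:Xi}
\end{align}
This is the step that requires $p\ge3$. Apply \eqref{eq:Xi} and Lemma~\ref{lem:split} to all but the last two terms of \eqref{eq:dt}, and bound those two using $|\Xi|\le LK^2$. Since $\frac1r\sum_{k\ge1}x_k^{-2}\le2r$ and $\frac1r\sum_k\sqrt{d_k}\le r^{-1/2}$, we get
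\[
\big|\partial_tf-\Xi(P^{t,B})\big|\le C\Big(r\sqrt{\frac{\log N}{\eps N}}+\frac1{\sqrt r}\Big).
\]
With our choice of $r$ and $\eps$, this is at most $CN^{-1/10}$.
\end{proof}

\section{The Bounds on the Crisanti--Sommers Functional}\label{sec:CS}

Both bounds in Theorem~\ref{thm:CS} come from the following approximate identity.

\begin{lem}\label{lem:interp}
There is a continuous map $P\mapsto B(P)$ from $\cK_N$ to $B^\star+\cA_N$ such that
\[
\Big|2F_N-\Big[\Xi(Q)-\Xi(P)+\langle P,B(P)\rangle-\psi_N(B(P))\Big]\Big|\le CN^{-1/10}.
\]
\end{lem}

\subsection{An Adaptive Interpolation}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
The gradient of $\Xi$ for $\langle\cdot,\cdot\rangle$ is the matrix $\nabla\Xi(R)$ with entries $\sum_{p\ge3}p\,\beta_p(i)\beta_p(j)R_{ij}^{p-1}$. By the Schur product theorem, $0\le R\le R'$ implies $0\le\nabla\Xi(R)\le\nabla\Xi(R')$. For $P,P'\in\cK_N$, the path
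\[
V(P,P')=\int_0^1\nabla\Xi\big(sP+(1-s)P'\big)\,ds
\]
therefore belongs to $\cA_N$. It satisfies $\langle V(P,P'),P'-P\rangle=\Xi(P')-\Xi(P)$.

Fix $P\in\cK_N$ and solve, backward in time,
\begin{equation}\label{eq:ode}
\frac d{dt}B^t=-V\big(P,P^{t,B^t}\big),\qquad B^1=B^\star .
\end{equation}
On paths with positive definite increments, the Gaussian densities of the $z_k$ are smooth in $B$. The right side of \eqref{eq:ode} is thus bounded, jointly continuous, and locally Lipschitz in $B$ uniformly in $t$ and $P$. Since $V\in\cA_N$, the solution stays in a compact subset of $B^\star+\cA_N$. It exists on $[0,1]$, and $B(P):=B^0$ is continuous in $P$.

Write $P^t=P^{t,B^t}$. By Lemma~\ref{lem:HJ},
\begin{align*}
\frac d{dt}\Big[f(t,B^t)-\langle P,B^t\rangle\Big]&=\partial_tf(t,B^t)-\langle P^t-P,V(P,P^t)\rangle\\
&=\Xi(P)+O(N^{-1/10}).
\end{align*}
By \eqref{eq:grad}, both $f(1,B^\star)-f(1,0)$ and $\langle P,B^\star\rangle$ lie in $[0,r_N\eps]$, and $r_N\eps\le N^{-1/10}$. Integrating over $t$ and using \eqref{eq:ends} proves the lemma.
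\end{proof}

\subsection{Completing the Proof}

The lower bound uses one more fact, which is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:convex}
The function $\psi_N$ is convex on $\cA$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:CS}]
\emph{Upper bound.} Given $P\in\cK$, let $\bar P\in\cK_N$ be its average over each interval of length $1/r_N$ in the partition. If $\frac1n\tr P$ increases by $d$ over such an interval, then $\|P(u)-\bar P(u)\|_2\le\sqrt{Kd}$ there. These increments sum to at most $1$, so \eqref{eq:Xi} gives $|\Xi(P)-\Xi(\bar P)|\le Cr_N^{-1/2}$. Also $\langle\bar P,B\rangle=\langle P,B\rangle$ for $B\in\cA_N$. Lemma~\ref{lem:interp} applied to $\bar P$ now gives
\[
F_N\le\sC_N(P)+CN^{-1/10}.
\]

\emph{Lower bound.} The map $P\mapsto P^{0,B(P)}$ sends the compact convex set $\cK_N$ continuously into itself. By Brouwer's theorem it has a fixed point $P$. Proposition~\ref{prop:convex} and \eqref{eq:grad} imply
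\[
\psi_N(B)\ge\psi_N(B(P))+\langle P,B-B(P)\rangle\qquad\text{for all }B\in\cA .
\]
So the supremum in \eqref{eq:CS} is attained at $B(P)$, and Lemma~\ref{lem:interp} gives $F_N\ge\sC_N(P)-CN^{-1/10}$.
\end{proof}

\section{The Limit for Orthonormal Copies}\label{sec:limit}

In this section and the next we work in the setting of Subsection~\ref{sub:ortho}. Constants may now depend on $\alpha$ and the mixture.

We may assume that $\beta_2=0$. Indeed, $\sigma\sigma^\T=N(I-\Pi)$ for a projection $\Pi$ of rank $N-n$. If $g$ is the matrix of $2$-spin couplings, then $H^{(2)}(\sigma)=\beta_2\sqrt N(\tr g-\tr g\Pi)$. Hence $\E\max|H^{(2)}|\le CN(1+N-n)$, which is $o(Nn)$ when $\alpha=1$.

For a nondecreasing step function $q:[0,1)\to[0,1]$, define
\[
\sP_N(q)=\frac12\Big[\xi(1)-\psi_N\big(\xi'(q)I\big)+\int_0^1\theta(q(u))\,du\Big].
\]
By \eqref{eq:grad}, $\sP_N$ is Lipschitz in $L^1$, uniformly in $N$. We first prove the following lemma, and then compute the limit of $\sP_N$.

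\begin{lem}\label{lem:scalar}
We have $F_N=\inf_q\sP_N(q)+O(N^{-1/10})$.
\end{lem}

\subsection{Reduction to Scalar Paths}

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
If $B$ takes values in multiples of the identity, then $\bP$ is invariant under permutations of the $n$ columns. Each $P_k$ then has a constant diagonal entry $q_k\in[0,1]$ and a constant off-diagonal entry $c_k$. As $nc_k$ is a difference of two eigenvalues of $P_k$, we have $|c_k|\le1/n$. Thus $\Xi(P_k)=\xi(q_k)+O(n^{-2})$.

Let $B^t=B^\star+b^tI$ be a $C^1$ curve in $B^\star+\cA_N$ with $b^1=0$, and let $q^t$ be the diagonal entry of $P^{t,B^t}$. Lemma~\ref{lem:HJ} gives
\[
\frac d{dt}f(t,B^t)=\int_0^1\big(\xi(q^t)+q^t\,\dot b^t\big)\,du+O(N^{-1/10}).
\]
Removing $B^\star$ at either endpoint changes $f$ by at most $N^{-1/10}$. So \eqref{eq:ends} yields
\begin{equation}\label{eq:sum}
2F_N=\xi(1)-\psi_N(b^0I)-\int_0^1\!\!\int_0^1\big(\xi(q^t)+q^t\,\dot b^t\big)\,du\,dt+O(N^{-1/10}).
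\end{equation}

For the upper bound, it suffices by the Lipschitz property to consider $q$ on the partition $k/r_N$. Take $b^t=(1-t)\xi'(q)$. Since $\xi$ is convex on $[0,1]$, we have $\xi(q^t)-q^t\xi'(q)\ge-\theta(q)$. Therefore $F_N\le\sP_N(q)+O(N^{-1/10})$.

For the lower bound, solve $\dot b^t=-\xi'(q^t)$ backward from $b^1=0$, as for \eqref{eq:ode}. The integrand in \eqref{eq:sum} is then $-\theta(q^t)$. Define the nondecreasing step function $q$ by
\[
\xi'(q)=\int_0^1\xi'(q^t)\,dt=b^0 .
\]
The function $\theta\circ(\xi')^{-1}$ has derivative $(\xi')^{-1}$, so it is convex. Jensen's inequality gives $\int_0^1\theta(q^t)\,dt\ge\theta(q)$, and hence $F_N\ge\sP_N(q)-O(N^{-1/10})$.
\end{proof}

\subsection{The Limit of the Recursion}

Consider functions $\phi_N(y)$ on $\R^{N\times n}$ that depend only on $\mu_y$ and are $1$-Lipschitz for $W_1$. By Mirsky's inequality for singular values, the latter is the same as being $\frac1n$-Lipschitz for the nuclear norm. We write $\phi_N\to\phi$ if $\phi_N(y_N)\to\phi(\mu)$ whenever $\mu_{y_N}\to\mu$ in $\cM_1$. It is enough to check this for sequences with bounded operator norm.

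\begin{lem}\label{lem:step}
Let $\phi_N\to\phi$, let $x,a>0$, and define
\[
\tilde\phi_N(y)=\frac1{xNn}\log\E\exp\Big(xNn\,\phi_N\big(y+\sqrt{a/N}\,g\big)\Big).
\]
Then $\tilde\phi_N$ is of the same type, and $\tilde\phi_N\to\tilde\phi$, where
\begin{equation}\label{eq:step}
\tilde\phi(\nu)=\sup_{\mu\in\cM_2}\Big\{\phi(\mu)-\frac1x\sJ_a(\nu,\mu)\Big\}\qquad\text{for }\nu\in\cM_2 .
\end{equation}
\end{lem}

\begin{proof}
Invariance under $O(N)\times O(n)$ and the nuclear norm bound both pass to $\tilde\phi_N$. Let $y_N$ have bounded operator norm, with $\mu_{y_N}\to\nu$, and put $w=\sqrt{a/N}\,g$. Shift the Gaussian measure by $y_N$ and average over the singular vectors of $w$. This gives
\[
x\tilde\phi_N(y_N)=\frac1{Nn}\log\E\exp\Big(Nn\big[x\phi_N(w)+\sI_N(w/a,y_N)\big]\Big)-\frac{\|\mu_{y_N}\|^2}{2a}.
\]
By \eqref{eq:Ilip}, the bracket is a uniformly $W_1$-Lipschitz function of $\mu_w$. It converges to $x\phi(\mu)+\sI_\alpha(a^{-1}\mu,\nu)$, uniformly on the sets $\{\|\mu\|\le c\}$, which are compact in $\cM_1$. Moreover,
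\[
\E\exp\big(Nn\|\mu_w\|^2/4a\big)=2^{Nn/2}.
\]
This gives exponential tightness in $\cM_1$, so the large deviation principle \eqref{eq:J} holds in $\cM_1$. It also gives the tail condition in Varadhan's lemma, because the bracket grows at most linearly in $\|\mu_w\|$. Varadhan's lemma proves convergence, and \eqref{eq:step} for compactly supported $\nu$.

Since $J_{2a}\ge0$, we have
\begin{equation}\label{eq:coercive}
J_a(\mu)\ge\frac{\|\mu\|^2}{4a}-\frac{\log2}2 .
\end{equation}
When $\|\nu\|$ is bounded, the supremum in \eqref{eq:step} can therefore be restricted to bounded $\|\mu\|$. By \eqref{eq:Ilip}, both sides of \eqref{eq:step} are then $W_2$-continuous in $\nu$. The identity extends to $\cM_2$.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Sequences \eqref{eq:seq} define a function $q$ with $r+1$ steps, equal to $q_k$ on $[x_k,x_{k+1})$, where $x_0=0$ and $x_{r+1}=1$. For the path $\xi'(q)I$ we have $z_0=0$. Summation by parts gives
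\[
\sP_N(q)=\frac{X_0(0)}{Nn}-\frac12\sum_{k=1}^rx_k\big(\theta(q_k)-\theta(q_{k-1})\big),
\]
where $X_0$ is computed at $t=0$. The recursion starts from $\frac1{Nn}X_r(\sqrt Ny)=\sI_N(y,e)$, where $e$ has all singular values equal to $1$. By \eqref{eq:Ilip}, this function is $1$-Lipschitz for $W_1$, and its limit is $\sI_\alpha(\cdot,\delta_1)$. Applying Lemma~\ref{lem:step} $r$ times shows that $\sP_N(q)\to\sP_\alpha(x,q)$.

The nondecreasing functions from $[0,1)$ to $[0,1]$ form a totally bounded subset of $L^1$, in which those given by \eqref{eq:seq} are dense. Since the $\sP_N$ are uniformly Lipschitz, they converge uniformly, and their infima converge to $\inf\sP_\alpha$. Lemma~\ref{lem:scalar} finishes the proof.
\end{proof}

\section{The Ground State Energy}\label{sec:GS}

We prove Theorem~\ref{thm:GS} by sending the temperature to zero in Theorem~\ref{thm:limit}. Let $F_N(\beta)$ and $\sP^\beta_\alpha$ be the free energy and the Parisi functional of $\beta H$. Put $G_N=\frac1{Nn}\E\max H$ and $\sG_*=\inf\sG_\alpha$.

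\begin{proof}[Proof of Theorem~\ref{thm:GS}]
(a)~\emph{Approximating the maximum.} Let $0<\delta<1$. By the volume bound in a normed space of dimension $Nn$, the set $\Sigma$ is covered by at most $(3/\delta)^{Nn}$ operator norm balls of radius $\delta\sqrt N$ centered in $\Sigma$. By invariance, every such ball has $\lambda$-measure at least $(\delta/3)^{Nn}$.

For $R=R(\sigma,\tau)$ we have $1-R_{ii}^p\le p(1-R_{ii})$ and $\sum_{j\ne i}R_{ij}^2\le2(1-R_{ii})$. Therefore
\[
\E(H(\sigma)-H(\tau))^2=2N\sum_p\beta_p^2\Big(n-\sum_{i,j}R_{ij}^p\Big)\le2L|\sigma-\tau|^2\le2Ln\|\sigma-\tau\|_{\op}^2 .
\]
By Dudley's bound, the supremum of $|H(\sigma)-H(\tau)|$ over pairs with $\|\sigma-\tau\|_{\op}\le\delta\sqrt N$ has mean at most $CNn\,\delta\sqrt{\log(3/\delta)}$. Restricting the partition function to the ball around a maximizer gives
\begin{equation}\label{eq:GF}
0\le G_N-\frac{F_N(\beta)}\beta\le\frac{\log(3/\delta)}\beta+C\delta\sqrt{\log(3/\delta)} .
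\end{equation}
The maximum of a linear Hamiltonian is a nuclear norm, and the same restriction gives
\begin{equation}\label{eq:Izero}
(1-\delta)\int s\,d\mu-\frac{\log(3/\delta)}\beta\le\frac{\sI_\alpha(\beta\mu,\delta_1)}\beta\le\int s\,d\mu .
\end{equation}

\medskip\noindent(b)~\emph{The limit of the functional.} Since $\chi_\alpha(\beta\mu)=\chi_\alpha(\mu)+\log\beta$, we have $\sJ_{\beta^2a}(\beta\nu,\beta\mu)=\sJ_a(\nu,\mu)$. Suppose that $x_r<\beta$. Rescaling the measures in \eqref{eq:parisi} and using \eqref{eq:Izero}, we obtain
\[
(1-\delta)\,\sG_\alpha\big((1-\delta)x,q\big)-\delta\beta\theta(1)-\frac{\log(3/\delta)}\beta\le\frac{\sP^\beta_\alpha(x/\beta,q)}\beta\le\sG_\alpha(x,q).
\]
For the left inequality we also used $\sum_kx_k(\theta(q_k)-\theta(q_{k-1}))\le\beta\theta(1)$. As $F_N(\beta)\ge0$, the right inequality shows that $\sG_*\ge0$. Taking $\delta=\beta^{-2}$, we conclude that $\beta^{-1}\inf\sP^\beta_\alpha\to\sG_*$ as $\beta\to\infty$. Theorem~\ref{thm:limit} and \eqref{eq:GF} then give $G_N\to\sG_*$.

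\medskip\noindent(c)~\emph{The strict inequality.} For $\xi(q)=q^p$ with $p\ge3$, the ground state energy of a single copy is \cite{ABC,CSen}
\begin{equation}\label{eq:E0}
\min_{x,d>0}\frac12\Big[x+pd+\frac1x\log\frac{x+d}d\Big].
\end{equation}
Let $(x,d)$ be a minimizer. The choice $r=1$ gives
\[
\sG_*\le\sup_\mu\Big\{\int s\,d\mu-\frac{J_p(\mu)}x\Big\}-\frac{x(p-1)}2 .
\]
By \eqref{eq:coercive} and lower semicontinuity of $J_p$, the supremum is attained at some $\mu$. This measure has finite entropy, so it is not a point mass. With $b=p(x+d)$, it follows that
\[
\int s\,d\mu<\frac{\|\mu\|^2}{2b}+\frac b2 .
\]
With $a=b/d$, formula \eqref{eq:J} gives
\[
\frac{\|\mu\|^2}{2b}-\frac{J_p(\mu)}x=\frac1{2x}\log\frac{x+d}d-\frac{J_a(\mu)}x\le\frac1{2x}\log\frac{x+d}d .
\]
Combining the last three displays shows that $\sG_*$ is strictly smaller than \eqref{eq:E0}.
\end{proof}

\appendix

\section{Appendix: Convexity of the Matrix Model}\label{app}

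Here we prove Proposition~\ref{prop:convex}. Convexity of the limit of $\psi_N$ for fixed $n$ and $H^{(2)}=0$ is due to \cite{HBC}, and convexity on orbits of the permutation group is due to \cite{BCHIM}. We need the statement on $\Sigma$ at finite $N$, so we include a proof. The condition that we propagate is a form of the matrix-valued log-concavity studied in \cite{CE}.

\subsection{A Second Order Inequality}

Let $s\in(0,1)$ and $h\in\R^J$, and let $\nabla$ act on $h$. We consider smooth functions $X(s,h)$ and $U=e^{mX}$, with $0<m\le1$, such that:
\begin{enumerate}
\item[(i)] $X(s,h+c\mathbf 1)=X(s,h)+c$ for all $c\in\R$;
\item[(ii)] $\partial_iU>0$, and $\partial_i\partial_jU\le0$ for $i\ne j$;
\item[(iii)] $|\partial_iDU|\le c_D\,\partial_iU$ for every mixed partial derivative $D$ in $(s,h)$.
\end{enumerate}
Summing (iii) over $i$ and using (i) gives $|DU|\le c_DU$. These properties hold for $U=\sum_i\lambda_ie^{h_i}$ with $\lambda_i>0$ and $m=1$. By the chain rule they are preserved when $m$ is decreased with $X$ fixed. They are also preserved when $U$ is averaged over a centered Gaussian shift of $h$ whose covariance is affine in $s$.

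By (i) and (ii), the Hessian $G=\nabla^2U$ has nonpositive off-diagonal entries and positive row sums $m\,\partial_iU$. Hence $G$ is positive definite. Looking at a largest coordinate of $G^{-1}v$ shows that
\begin{equation}\label{eq:inv}
\max_i|(G^{-1}v)_i|\le\max_i\frac{|v_i|}{m\,\partial_iU}.
\end{equation}

For a symmetric matrix $S$ and $u\in\R^J$, define the constant coefficient operator
\[
\Theta_{S,u}=\partial_s+\tfrac12\tr(S\nabla^2)+u\cdot\nabla .
\]
We call $X$ \emph{$m$-admissible} if (i)--(iii) hold and $\min_u\Theta_{S,u}^2U\le0$ at every point, for every $S$. For $U=\sum_i\lambda_ie^{h_i}$ we have $\Theta_{S,u}^2U=\sum_i\lambda_ie^{h_i}(S_{ii}/2+u_i)^2$, whose minimum is $0$. So $\log\sum_i\lambda_ie^{h_i}$ is $1$-admissible.

\begin{lem}\label{lem:power}
If $X$ is $m$-admissible, then it is $m'$-admissible for $0<m'<m$, and $\inf_u\Theta_{S,u}^2X\le0$.
\end{lem}

\begin{proof}
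Fix a point, and let $\pi=\nabla X$ and $\Gamma=\nabla^2X$ be the values there. The chain rule gives, at that point,
\[
\frac{\Theta_{S,u}^2U}{mU}=\Theta_{S,u+mS\pi}^2X+\frac m2\tr(S\Gamma S\Gamma)+m\Big(\Theta_{S,u}X+\frac m2\pi^\T S\pi\Big)^2 .
\]
By (i), adding a multiple of $\mathbf 1$ to $u$ leaves the first term unchanged and can make the last term vanish. Therefore
\[
\frac{\min_u\Theta_{S,u}^2U}{mU}=\inf_u\Theta_{S,u}^2X+\frac m2\tr(S\Gamma S\Gamma).
\]
The matrix $G/(mU)=\Gamma+m\pi\pi^\T$ is positive definite, $\Gamma\mathbf 1=0$ and $\pi\cdot\mathbf 1=1$. It follows that $\Gamma\ge0$, so the trace is nonnegative. The right side is thus nondecreasing in $m$.
\end{proof}

\begin{lem}\label{lem:heat}
Let $X$ be $m$-admissible, and let $\zeta_s$ be a centered Gaussian vector whose covariance $\kappa(s)$ is affine in $s$. Then $\frac1m\log\E e^{mX(s,h+\zeta_s)}$ is $m$-admissible.
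\end{lem}

\begin{proof}
By the heat equation, applying $\Theta_{S,u}^2$ to $\E U(s,h+\zeta_s)$ gives the average of $\Theta_{S+\dot\kappa,u}^2U$. We may therefore assume that $\kappa$ is constant. Write $\kappa=\sum_le_le_l^\T$. Let $h_t=h+\sum_le_lW^l_t$ for independent Brownian motions $W^l$, and put
\[
U_t(s,\cdot)=\E U(s,\cdot+\sqrt{1-t}\,\zeta),\qquad0\le t\le1 .
\]
Every derivative of $U_t$ in $(s,h)$, evaluated at $h_t$, is a martingale.

With $G=\nabla^2U_t$ and $v=\nabla\Theta_{S,0}U_t$, define
\[
Y(t,h,S)=\min_u\Theta_{S,u}^2U_t=\Theta_{S,0}^2U_t-v^\T G^{-1}v .
\]
The minimum is attained at $u^*=-G^{-1}v$. Let $\Theta$ be $\Theta_{S,u^*}$ with its coefficients frozen, and put
\[
\eta_l=-G^{-1}\nabla^2(\Theta U_t)\,e_l .
\]
Both $u^*$ and $\eta_l$ are affine in $S$. By (iii) and \eqref{eq:inv}, their coefficients are bounded uniformly in $(t,h)$.

For fixed $S$, It\^o's formula shows that $Y(t,h_t,S)$ has drift $-\sum_l\eta_l^\T G\eta_l$. The derivative of $Y$ in $S$ in a direction $\dot S$ is $\tr(\dot S\,\nabla^2\Theta U_t)$. Now let $S_t$ start from $S$ and solve the linear equation
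\[
\dot S_t=-\sum_l\big(\eta_le_l^\T+e_l\eta_l^\T\big),
\]
with $\eta_l$ evaluated at $(t,h_t,S_t)$. This adds $2\sum_l\eta_l^\T G\eta_l$ to the drift, so $Y(t,h_t,S_t)$ is a local submartingale. The process $S_t$ is bounded, and $|Y|\le cU_t(s,h_t)\le c'e^{|h_t|}$ for some constants $c,c'$. So it is a true submartingale, and
\[
Y(0,h,S)\le\E Y(1,h_1,S_1)\le0 .\qedhere
\]
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
Take two paths on a common partition, and join them by a segment with parameter $s$. We must show that $\Phi(s)=\E X_0(z_0)$ is concave. For a bounded function $h$ on $\Sigma$, let $\Phi(s,h)$ be the same quantity with $h(\sigma)$ added to the Hamiltonian. It is convex in $h$. Its derivative at $h=0$ is the law of $\sigma$ under $\bP$, which is $\lambda$ by (a). Therefore
\begin{equation}\label{eq:lagr}
\Phi(s)=\inf_h\Big\{\Phi(s,h)-\int h\,d\lambda\Big\}.
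\end{equation}

Partition $\Sigma$ into $J$ cells of small diameter and positive masses $\lambda_i$. Equation \eqref{eq:lagr} remains true when $h$ is required to be constant on cells. We make two approximations.

First, evaluate all Gaussian fields at one chosen point of each cell. By \eqref{eq:der} and uniform continuity of the covariances, this changes $\Phi(s,h)$ by an amount that vanishes with the diameter, uniformly in $(s,h)$.

Second, replace the final expectation $\E X_0$ by $\frac1m\log\E e^{mX_0}$ with $0<m<x_1$. By Gaussian concentration the change is $O(m)$, again uniformly in $(s,h)$.

Call the resulting function $X(s,h)$, with $h\in\R^J$. It is obtained from $\log\sum_i\lambda_ie^{h_i}$ by the operations of Lemmas~\ref{lem:power} and~\ref{lem:heat}, so it is $m$-admissible. Jensen's inequality gives $X(s,h)\ge\max_i(h_i+\log\lambda_i)$. Hence
\[
\Psi(s)=\min_h\Big\{X(s,h)-\sum_i\lambda_ih_i\Big\}
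\]
is attained. The Hessian $\nabla^2X$ is positive definite modulo $\mathbf 1$, so the minimizer is unique modulo $\mathbf 1$ and smooth in $s$. At the minimizer, Lemma~\ref{lem:power} with $S=0$ gives
\[
\Psi''(s)=\inf_u(\partial_s+u\cdot\nabla)^2X\le0 .
\]
Thus $\Phi$ is a uniform limit of concave functions on $(0,1)$. It is continuous on $[0,1]$, so it is concave there.
\end{proof}

\end{document}
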